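\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\CA}{\mathcal A}
\newcommand{\CS}{\mathcal S}
\newcommand{\CK}{\mathcal K}
\newcommand{\kk}{\mathbf k}
\newcommand{\GG}{\mathbf G}
\newcommand{\TT}{\mathbf S}
\newcommand{\UU}{\mathbf U}
\newcommand{\eps}{\varepsilon}
\newcommand{\ess}{\mathrm{ess}}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\rank}{rank}
\newcommand{\step}[1]{\medskip\noindent$\bullet$ \emph{#1:}}

\begin{document}

\title[Tempered representations and the type I property]{On tempered representations and the type I property for locally compact groups}
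\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a second countable locally compact group. We show that $G$ is of type I as soon as its reduced $C^*$-algebra is of type I. The same holds for the CCR property, and for arbitrary separable crossed products. It follows that a group with a closed cocompact subgroup of type I is itself of type I. In particular, the type I theorem for algebraic groups over local fields of characteristic zero, including the reductive case, follows from the case of split solvable groups, and it holds for all finite central extensions. The proofs rest on a Jensen inequality, which bounds the essential norms in any irreducible unitary representation by an average over the tempered dual.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a second countable locally compact group. Its \textbf{unitary dual} $\widehat G$ is the spectrum of the full group $C^*$-algebra $C^*(G)$. A unitary representation of $G$ is \textbf{tempered} if it is weakly contained in the regular representation, that is, if it factors through the reduced $C^*$-algebra $C^*_r(G)$. The irreducible tempered representations form a closed subset of $\widehat G$, the \textbf{tempered dual}, which is all of $\widehat G$ only when $G$ is amenable. As a rule, the tempered dual is by far the more accessible of the two spaces.

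By Glimm's theorem \cite{Glimm}, the spectrum of a separable $C^*$-algebra is a countably separated Borel space exactly when the algebra has the following property.

\begin{definition}
A separable $C^*$-algebra $B$ is of \textbf{type I} if each of its factor representations generates a von Neumann algebra of type I. Equivalently, $\tau(B)$ contains a non-zero compact operator for every $\tau\in\widehat B$ (see \cite[Theorem 9.1]{Dixmier-C*}). The group $G$ is of type I if $C^*(G)$ is of type I.
\end{definition}

Our main result is that this property is decided by the tempered representations alone.

\begin{theorem}\label{Main}
A second countable locally compact group $G$ is of type I if and only if $C^*_r(G)$ is of type I.
\end{theorem}

Thus, if the tempered dual of $G$ is countably separated, then so is the whole unitary dual. If $G$ has a factor representation which is not of type I, then it has a tempered one. As a consequence, we obtain a general permanence property.

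\begin{theorem}\label{Cocompact}
Let $H$ be a closed subgroup of a second countable locally compact group $G$ such that $G/H$ is compact. If $H$ is of type I, then $G$ is of type I.
\end{theorem}

Let us compare these statements with earlier work.

\begin{remark}
\begin{enumerate}
\item[(i)] Theorem~\ref{Main} is trivial for amenable groups. It is also known for discrete groups: a type I algebra is nuclear, and a discrete group with nuclear reduced $C^*$-algebra is amenable \cite{Lance}. In general no such reduction is possible, as semisimple groups show. We know of no earlier result for arbitrary groups.
\item[(ii)] One cannot replace $C^*_r(G)$ by the group von Neumann algebra. Mackey \cite{Mackey} found a group which is not of type I although its regular representation is.
\item[(iii)] For normal $H$, Theorem~\ref{Cocompact} is a classical application of Mackey's theory (see \cite{BE}). When $G/H$ carries an invariant probability measure, it is due to Kallman \cite{Kallman}. Neither case covers a proper parabolic subgroup of a reductive group. For the regular representation alone, passing to a cocompact subgroup is an old idea; compare \cite{GK}.
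\item[(iv)] Caprace, Kalantar and Monod \cite{CKM} conjectured that a cocompact amenable subgroup is necessary for the type I property. Theorem~\ref{Cocompact} goes in the opposite direction and gives a sufficient condition. Note that the type I property does not descend from $G$ to $H$, even for normal $H$ (see \cite{CC}).
\end{enumerate}
\end{remark}

Bekka and Echterhoff \cite{BE} proved that linear algebraic groups over local fields of characteristic zero are of type I; the real case is due to Dixmier \cite{Dixmier-alg}. Their proof uses the theorems of Harish-Chandra \cite{HC} and Bernstein \cite{Bernstein} on reductive groups. It also needs an extension of Bernstein's theorem to finite covers satisfying a commutation condition. Theorem~\ref{Cocompact} removes the need for all of these. From the case of split solvable groups, where the only connected reductive groups involved are tori, we deduce the following.

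\begin{corollary}\label{Algebraic}
Let $\GG$ be a linear algebraic group over a local field $\kk$ of characteristic zero. Then $\GG(\kk)$ is of type I, and so is every locally compact central extension of $\GG(\kk)$ by a finite group.
\end{corollary}

In the same way, let $G=KAN$ be a connected semisimple Lie group with arbitrary centre $Z$. Then $G$ is of type I simply because its cocompact subgroup $Z\times AN$ is.

Recall that a $C^*$-algebra $B$ is \textbf{CCR} if $\tau(B)$ consists of compact operators for every $\tau\in \widehat B$, and that $G$ is a CCR group if $C^*(G)$ is CCR. Our next result is the analogue of Theorem~\ref{Main} for this property.

\begin{theorem}\label{CCR}
A second countable locally compact group $G$ is CCR if and only if $C^*_r(G)$ is CCR.
\end{theorem}

For totally disconnected $G$, this says that all irreducible unitary representations are admissible as soon as the tempered ones are. Admissibility has so far been proved for one family of groups at a time, most recently for boundary-transitive groups acting on trees \cite{HM}. Theorem~\ref{CCR} does not by itself reprove the CCR property of reductive groups, since their proper parabolic subgroups are not CCR.

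The three theorems are the case $A=\mathbf C$ of a result on crossed products.

\begin{theorem}\label{Crossed}
Let $G$ be a second countable locally compact group acting continuously on a separable $C^*$-algebra $A$.
\begin{itemize}
\item[(i)] $A\rtimes G$ is of type I if and only if $A\rtimes_r G$ is of type I.
\item[(ii)] $A\rtimes G$ is CCR if and only if $A\rtimes_r G$ is CCR.
\item[(iii)] Let $H$ be a closed cocompact subgroup of $G$. If $A\rtimes H$ is of type I (respectively, CCR), then so is $A\rtimes G$.
\end{itemize}
\end{theorem}

For a semisimple group, the non-tempered representations are reached from the tempered ones by analytic continuation. The following inequalities are a substitute for this which is available for every group. We fix a length function $\ell$ on $G$ as in Lemma~\ref{Length} below, and write $d(f)$ for the supremum of $\ell$ on the set where $f\in C_c(G)$ does not vanish. We denote by $\|T\|_\ess$ the distance from an operator $T$ to the compact operators.

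\begin{theorem}\label{Jensen}
For every $\pi\in\widehat G$ there exists a Borel probability measure $m$ on $\Prim C^*_r(G)$ such that, for all $f\in C_c(G)$,
\begin{align*}
\log\|\pi(f)\|&\le d(f)+\int \log\|\tau(f)\|\,dm(\tau),\\
\log\|\pi(f)\|_\ess&\le d(f)+\int \log\|\tau(f)\|_\ess\,dm(\tau).
\end{align*}
Here $\tau$ stands for any irreducible representation with the given kernel.
\end{theorem}

The first inequality is modelled on Bishop's Jensen measures for commutative Banach algebras \cite{Bishop}. The main point is that it implies the second one. For this we use polynomial identities, whose role in representation theory goes back to Godement \cite{Godement}. We construct the identities we need by a dimension count in the spirit of Regev \cite{Regev}.

\section{Some preliminary results}

In this section and the next, $G$ is a second countable locally compact group with left Haar measure $\mu$, and $\alpha$ is a continuous action of $G$ on a separable $C^*$-algebra $A$. We set $\log 0=-\infty$.

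\subsection{Length functions and crossed products}

Length functions of exponential growth are well known to exist (see \cite{HP}). We include a construction.

\begin{lemma}\label{Length}
There exist a function $\ell:G\to[0,\infty)$, bounded on compact sets, and a constant $C$ such that
$$
\ell(s^{-1})=\ell(s),\qquad \ell(st)\le \ell(s)+\ell(t),\qquad \mu(\{\ell<R\})\le Ce^R
$$
for all $s,t\in G$ and $R>0$.
\end{lemma}

\begin{proof}
Let $V=K_1\subset K_2\subset\cdots$ be compact symmetric neighbourhoods of $e$ such that every compact set lies in some $K_n$. Choose finite sets $F_n$ with $VK_n\subset F_nV$, and put $c_n=\log(2^{n+1}|F_n|)$. Define
$$
\ell(s)=\inf\{c_{n_1}+\dots+c_{n_j}\ :\ j\ge1,\ s\in K_{n_1}\cdots K_{n_j}\}.
$$
This function is symmetric, subadditive and bounded on compact sets. We have $K_{n_1}\cdots K_{n_j}\subset F_{n_1}\cdots F_{n_j}V$, and therefore
$$
\mu(\{\ell<R\})\le \mu(V)\,e^R\sum_{j\ge1}\Big(\sum_{n\ge 1}|F_n|e^{-c_n}\Big)^j=\mu(V)\,e^R. \qedhere
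$$
\end{proof}

Let $\CA=C_c(G,A)$ be the convolution $*$-algebra of the action; we refer to \cite{Williams} for crossed products. Its completions for the norms $\|\cdot\|_{\max}$ and $\|\cdot\|_r$ are $A\rtimes G$ and $A\rtimes_rG$. For $x\in\CA$, put $d(x)=\sup\{\ell(s): x(s)\ne0\}$, with $d(0)=0$. For $x,y\in\CA$ and $\lambda\in\mathbf C\setminus\{0\}$ we have
\begin{equation}\label{degree}
\begin{gathered}
d(x+y)\le\max\{d(x),d(y)\},\qquad d(xy)\le d(x)+d(y),\\
d(x^*)=d(\lambda x)=d(x).
\end{gathered}
\end{equation}
So $d$ behaves like the degree of a polynomial. The next lemma is the analogue of the Bernstein--Walsh inequality. It is proved by the usual device of taking powers (compare \cite{CHH}).

\begin{lemma}\label{Walsh}
We have $\|x\|_{\max}\le e^{d(x)}\|x\|_r$ for all $x\in\CA$.
\end{lemma}

\begin{proof}
For $z\in \CA$, let
$$
\|z\|_2=\Big\|\int_G\alpha_s^{-1}\big(z(s)^*z(s)\big)\,d\mu(s)\Big\|^{1/2}.
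$$
The map $z\mapsto (s\mapsto \alpha_s^{-1}(z(s)))$ from $\CA$ to the Hilbert $A$-module $L^2(G,A)$ turns left convolution into the regular representation. Hence $\|yz\|_2\le\|y\|_r\|z\|_2$.

For a covariant representation $(\sigma,U)$ and a unit vector $\xi$, the Cauchy--Schwarz inequality gives
$$
\|(\sigma\rtimes U)(z)\xi\|\le\int_G\|\sigma(\alpha_s^{-1}(z(s)))\xi\|\,d\mu(s)\le\mu(\{z\neq0\})^{1/2}\|z\|_2 .
$$
Apply this to $z=y^{n+1}$, where $y=x^*x$. By Lemma~\ref{Length},
$$
\|y\|_{\max}^{n+1}\le\big(Ce^{(n+1)d(y)+1}\big)^{1/2}\|y\|_r^n\|y\|_2 .
$$
Taking $n$-th roots and letting $n\to\infty$, we get $\|y\|_{\max}\le e^{d(y)/2}\|y\|_r$. Since $d(y)\le 2d(x)$ and $d(x)\geq 0$, the claim follows.
\end{proof}

\subsection{The space of $C^*$-seminorms}\label{SS:seminorms}

Let $B=A\rtimes_rG$, a separable $C^*$-algebra. Let $\CS$ be the set of all $C^*$-seminorms on $B$, including $0$. These are the quotient norms by the closed ideals of $B$. With the topology of pointwise convergence, $\CS$ is compact and metrizable, and its Borel structure is generated by the evaluations $p\mapsto p(x)$. For $p\in\CS$, let $B_p=B/\ker p$. We view $\widehat{B_p}$ as a closed subset of $\widehat B$, so that $p(x)=\sup\{\|\tau(x)\|:\tau\in\widehat{B_p}\}$. We call $p$ \textbf{primitive} if $p=\|\tau(\cdot)\|$ for some $\tau\in\widehat B$.

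Choose a dense sequence $(b_j)_{j\geq 1}$ in the unit ball of $B$ and put
$$
\Phi(p)=\sum_{j\geq 1}2^{-j}p(b_j).
$$
The function $\Phi$ is continuous on $\CS$, and $\Phi(p')<\Phi(p)$ whenever $p'\le p$ and $p'\ne p$.

The elements $y\in B_p$ with $\sup\{\rank\tau(y):\tau\in\widehat{B_p}\}<\infty$ form a two-sided ideal. Let $J_p$ be its closure. We define $p_e\in\CS$ by letting $p_e(x)$ be the norm of the image of $x$ in $B_p/J_p$. Clearly $p_e\le p$. For $N\ge1$ and $x\in B$, we also put
$$
s_N(p,x)=\inf\big\{t>0\ :\ \rank\tau\big((|x|-t)_+\big)\le N\ \text{ for all }\tau\in\widehat{B_p}\big\}.
$$
Thus $s_N(p,x)\le p(x)$. For $t>0$, we have $s_N(p,x)\le t$ if and only if, for every $\tau\in\widehat{B_p}$, the spectral projection of $|\tau(x)|$ for $(t,\infty)$ has rank at most $N$.

\begin{lemma}\label{Essential}
\begin{itemize}
\item[(i)] The function $p\mapsto s_N(p,x)$ is lower semicontinuous, and $s_N(p,x)$ decreases to $p_e(x)$ as $N\to\infty$. In particular, $p\mapsto p_e$ is a Borel map.
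\item[(ii)] If $B$ is of type I and $p\ne0$, then $p_e\ne p$.
\item[(iii)] If $p=\|\tau(\cdot)\|$ with $\tau\in\widehat B$, then $p_e=\|\tau(\cdot)\|_\ess$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $t>0$ and $a=(|x|-t)_+$. The standard polynomial $\mathrm{St}_{2N}$ vanishes on $M_N(\mathbf C)$ but not on $M_{N+1}(\mathbf C)$ \cite{AL}. The image of an irreducible representation $\tau$ is strongly dense. Hence $\rank\tau(a)\le N$ if and only if $\tau$ annihilates all the elements
$$
\mathrm{St}_{2N}(ay_1a,\dots,ay_{2N}a),\qquad y_1,\dots,y_{2N}\in B.
$$
So $s_N(p,x)\le t$ if and only if $p$ vanishes on these elements, which is a closed condition on $p$.

Suppose that $s_N(p,x)\le t$. Let $g(u)=(1-t/u)_+$ for $u>0$, and $g(0)=0$. The element $y=xg(|x|)$ has rank at most $N$ in every $\tau\in\widehat{B_p}$, and $\|x-y\|\le t$. Hence $p_e(x)\le t$. Conversely, suppose that $p(x-y)\le t$, where $y$ has rank at most $N$ in every $\tau\in\widehat{B_p}$. Then $\tau(x)$ has norm at most $t$ on a subspace of codimension at most $N$. Hence $s_N(p,x)\le t$. This proves (i).

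(ii) A non-zero $C^*$-algebra of type I contains a non-zero element of rank at most one in every irreducible representation \cite[6.1.1, 6.1.3, 6.8.7]{Pedersen}. So $J_p\ne0$.

(iii) Identify $B_p$ with $\tau(B)$. Then $J_p$ consists of compact operators. If $\tau(B)$ contains a non-zero compact operator, it contains all of them. In that case every irreducible representation of $\tau(B)$ is either equivalent to the identity representation or zero on the compact operators \cite[4.1.10]{Dixmier-C*}. In both cases, $J_p$ is the ideal of compact operators in $\tau(B)$.
\end{proof}

\subsection{A polynomial identity}

We need a polynomial which vanishes as soon as a small proportion of its variables factor through a common projection of bounded rank.

\begin{proposition}\label{PI}
Let $N\ge1$ and $0<\eps<1$. There exist $k\ge1$ and a non-zero polynomial
$$
P=\sum_{\sigma\in \mathrm{Sym}(k)}c_\sigma\, X_{\sigma(1)}\cdots X_{\sigma(k)},\qquad c_\sigma\in\mathbf C,
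$$
with the following property. Let $Q$ be a projection of rank at most $N$ on a Hilbert space, and let $Z_1,\dots,Z_k$ be bounded operators such that $Z_i=Z_iQ$ for more than $\eps k$ indices $i$. Then $P(Z_1,\dots,Z_k)=0$.
\end{proposition}

\begin{proof}
Let $k$ be large and $l=\lfloor\eps k\rfloor$. Fix $S\subset\{1,\dots,k\}$ with $|S|=l+1$. Cut each of the $k!$ monomials after every letter $X_i$ with $i\in S$. This gives a unique factorization
$$
w=w_0w_1\cdots w_lw_{l+1},
$$
in which each of $w_0,\dots,w_l$ ends with such a letter and $w_{l+1}$ may be empty. Call two monomials $S$-equivalent if they differ by a permutation of the blocks $w_1,\dots,w_l$. There are $k!/l!$ classes, each with $l!$ elements.

Assume that $Z_i=Z_iQ$ for $i\in S$. Then $w_j(Z)=w_j(Z)Q$ for $0\leq j\le l$. So the contribution to $P(Z_1,\dots,Z_k)$ of the class of $w$ has the form
$$
w_0(Z)\Big(\sum_{\rho\in \mathrm{Sym}(l)}c'_\rho\,Y_{\rho(1)}\cdots Y_{\rho(l)}\Big)w_{l+1}(Z),\qquad Y_j=Qw_j(Z)Q,
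$$
where the $c'_\rho$ are the coefficients of the monomials in this class. The $Y_j$ lie in a matrix algebra of size at most $N$. Hence the contribution is zero if the polynomial in brackets vanishes identically on $M_N(\mathbf C)$. By multilinearity, it suffices to test this on matrix units. This amounts to $N^{2l+2}$ homogeneous linear equations in the $c'_\rho$.

Letting $S$ and the class vary, we obtain at most
$$
2^k\,\frac{k!}{l!}\,N^{2l+2}
$$
homogeneous linear equations in the $k!$ unknowns $c_\sigma$. Since $\lfloor\eps k\rfloor!$ grows faster than any exponential in $k$, this number is smaller than $k!$ for large $k$. So there is a non-zero solution.
\end{proof}

\subsection{Approximation of spectral projections}

The following Bernstein polynomials approximate a step function, while being essentially no larger than $t^n$.

\begin{lemma}\label{Cutoff}
Let $0<\theta_0\le1\le M$ and $0<\delta<1/2$. Put $r=1+\delta$ and $t_0=r(1-2\delta)$, so that $0<t_0<1<r$. The polynomials
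$$
\varphi_n(t)=\sum_{0\le j\le2\delta n}\binom nj(1-t/r)^j(t/r)^{n-j}
$$
have degree at most $n$ and the following properties:
\begin{itemize}
\item[(i)] $0\le\varphi_n\le1$ on $[0,r]$. Moreover, $\varphi_n\to0$ on $[0,t_0)$ and $\varphi_n\to1$ on $(t_0,r]$, pointwise.
\item[(ii)] If $\theta_0\le\theta\le M$ and $0\le t\le\theta$, then $|\varphi_n(t)|\le(\kappa\theta)^n$, where
$$
\kappa=(1+\delta)\Big(\frac{M}{\delta\theta_0}\Big)^{2\delta}.
$$
\end{itemize}
For fixed $\theta_0$ and $M$, we have $\kappa\to1$ as $\delta\to0$.
\end{lemma}

\begin{proof}
For $t\in[0,r]$, the number $\varphi_n(t)$ is the probability of at most $2\delta n$ successes in $n$ independent trials with success probability $1-t/r$. So (i) follows from the law of large numbers. In the situation of (ii), we have $|1-t/r|\le M$ and $(t/r)^{n-j}\le\theta^n\theta_0^{-j}$. Therefore
$$
|\varphi_n(t)|\le\theta^n\sum_{j\le2\delta n}\binom nj\Big(\frac M{\theta_0}\Big)^j
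\le\theta^n\Big(\frac M{\delta\theta_0}\Big)^{2\delta n}\sum_{j=0}^n\binom nj\delta^j=(\kappa\theta)^n. \qedhere
$$
\end{proof}

\subsection{Jensen measures}\label{SS:Jensen}

From now on, $\pi$ is an irreducible representation of $A\rtimes G$ on a Hilbert space $\HH$. The space $\HH$ is separable, and $\pi(\CA)$ is strongly dense in $\LL(\HH)$. Let $\Prob(\CS)$ be the weak$^*$ compact convex set of Borel probability measures on $\CS$.

\begin{definition}
A measure $m\in\Prob(\CS)$ is a \textbf{Jensen measure} for $\pi$ if
$$
\log\|\pi(x)\|\le d(x)+\int_\CS\log p(x)\,dm(p)\qquad\text{for all}\quad x\in\CA.
$$
It is \textbf{minimal} if it minimizes $\int\Phi\,dm$ among all Jensen measures for $\pi$.
\end{definition}

For $x\in\CA$ with $\pi(x)\ne0$, put
$$
h_x(p)=d(x)+\log p(x)-\log\|\pi(x)\|.
$$
This is a continuous function $\CS\to[-\infty,\infty)$, and it is bounded above. A measure $m$ is a Jensen measure if and only if $\int h_x\,dm\ge0$ for all such $x$. Since $m\mapsto\int h_x\,dm$ is upper semicontinuous, the Jensen measures form a compact set. By Lemma~\ref{Walsh}, this set contains the Dirac mass at $\|\cdot\|_r$. Hence \emph{minimal Jensen measures exist}. As $\pi\neq0$, every Jensen measure satisfies $m(\{0\})=0$.

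The next two lemmas are needed only for the CCR statements and for Theorem~\ref{Jensen}. The first one shows that the functions $h_x$ behave like a convex cone.

\begin{lemma}\label{Cone}
Let $x_1,\dots,x_l\in\CA$ with $\pi(x_i)\ne0$, and let $\lambda_1,\dots,\lambda_l,\eps>0$. There exist $x\in\CA$ with $\pi(x)\ne0$ and $c>0$ such that
$$
c\,h_x\le\lambda_1h_{x_1}+\dots+\lambda_lh_{x_l}+\eps\qquad\text{on }\CS.
$$
\end{lemma}

\begin{proof}
By induction, it suffices to treat the case $l=2$. Let $a_i=x_i^*x_i$; then $h_{a_i}\le2h_{x_i}$. For $\eta>0$, let $E_i\ne0$ be the spectral projection of $\pi(a_i)$ for $[e^{-\eta}\|\pi(a_i)\|,\infty)$. By irreducibility, there is $z\in\CA$ with $E_1\pi(z)E_2\ne0$. Put
$$
y_n=a_1^{n_1}\,z\,a_2^{n_2},\qquad n_i=\lceil n\lambda_i\rceil .
$$
The operator $\pi(a_i)$ is invertible on $E_i\HH$, with inverse of norm at most $e^{\eta}\|\pi(a_i)\|^{-1}$. Therefore
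$$
\|\pi(y_n)\|\ge\|E_1\pi(z)E_2\|\prod_{i=1,2}\big(e^{-\eta}\|\pi(a_i)\|\big)^{n_i}.
$$
Using \eqref{degree} and the fact that the $h_{x_i}$ are bounded above, we obtain
$$
h_{y_n}\le 2n(\lambda_1h_{x_1}+\lambda_2h_{x_2})+n\eta(\lambda_1+\lambda_2)+C
$$
on $\CS$, with a constant $C$ independent of $n$. Choose $\eta$ small and then $n$ large, and take $x=y_n$ and $c=1/(2n)$.
\end{proof}

\begin{lemma}\label{Minimax}
Let $\CK\subset\Prob(\CS)$ be compact and convex. Assume that for every $x\in\CA$ with $\pi(x)\ne0$ there is $\nu\in\CK$ with $\int h_x\,d\nu\ge0$. Then $\CK$ contains a Jensen measure for $\pi$.
\end{lemma}

\begin{proof}
Let $x_1,\dots,x_l\in \CA$ with $\pi(x_i)\neq0$, let $R>0$, and put $f_i=\max\{h_{x_i},-R\}$. These are real-valued continuous functions. Suppose that the compact convex set
$$
\Big\{\Big(\int f_1\,d\nu,\dots,\int f_l\,d\nu\Big):\nu\in\CK\Big\}\subset\mathbf R^l
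$$
is disjoint from $[0,\infty)^l$. Then there are $\lambda_i\ge0$, not all zero, and $\eps>0$ such that $\sum_i\lambda_i\int f_i\,d\nu\le-2\eps$ for all $\nu\in\CK$. Lemma~\ref{Cone} now yields an $x$ with $\int h_x\,d\nu<0$ for all $\nu\in\CK$, contrary to our assumption.

It follows that the closed sets $\{\nu\in\CK:\int\max\{h_x,-R\}\,d\nu\ge0\}$, for varying $x$ and $R$, have the finite intersection property. A measure in their intersection is a Jensen measure, by monotone convergence.
\end{proof}

\section{Proofs}

We keep the notation of Subsections~\ref{SS:seminorms} and~\ref{SS:Jensen}.

\subsection{Proof of Theorem~\ref{Jensen}}

The following proposition is the heart of the paper.

\begin{proposition}\label{Key}
Let $m$ be a Jensen measure for $\pi$. Then
$$
\log\|\pi(x)\|_\ess\le d(x)+\int_\CS\log p_e(x)\,dm(p)\qquad\text{for all}\quad x\in\CA.
$$
\end{proposition}

\begin{proof}
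We may assume that $\pi(x)$ is not compact and, after scaling, that $\|\pi(x)\|_\ess=1$. Let $b=x^*x$ and $M=\|b\|_r+1$. Fix $N\ge1$ and $0<\theta_0\le1$, and put
$$
\theta(p)=s_N(p,b)+\theta_0\in[\theta_0,M].
$$
We will show that
\begin{equation}\label{goal}
0\le d(b)+\int_\CS\log\theta(p)\,dm(p).
\end{equation}
This suffices. Indeed, as $N\to\infty$ and $\theta_0\to0$, the function $\theta(p)$ decreases to $p_e(b)=p_e(x)^2$, by Lemma~\ref{Essential}(i). The proposition then follows by monotone convergence, since $d(b)\le2d(x)$.

\step{First step} we approximate a spectral projection of $\pi(b)$ of infinite rank.

Let $0<\delta<1/2$, and let $r$, $t_0$, $\varphi_n$ and $\kappa$ be as in Lemma~\ref{Cutoff}. Since $\HH$ is separable, we may assume, by excluding countably many values of $\delta$, that $t_0$ is not an eigenvalue of $\pi(b)$. Let $E$ be the spectral projection of $\pi(b)$ for $(t_0,r]$.

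The largest point of the essential spectrum of $\pi(b)$ is $1$. Hence $E$ has infinite rank, and the spectrum of $\pi(b)$ meets $(r,\infty)$ in a finite set $\Lambda$. Put
$$
q(t)=t\prod_{\lambda\in\Lambda}(t-\lambda),\qquad g_n=q\,\varphi_n .
$$
The polynomial $g_n$ has no constant term. So $g_n(b)\in\CA$, and by \eqref{degree},
\begin{equation}\label{deg-gn}
d(g_n(b))\le(n+\deg q)\,d(b).
\end{equation}
The $g_n$ vanish on $\Lambda$. By Lemma~\ref{Cutoff}(i) and the spectral theorem, the operators $\pi(g_n(b))$ are uniformly bounded and converge strongly to
$$
T=q(\pi(b))E .
$$
As $q$ has no zero in $[t_0,r]$, the operator $T$ is invertible on $E\HH$.

\step{Second step} we construct elements $y_n\in \CA$ which stay large in $\pi$.

Let $0<\eps<1$, and let $k$ and $P$ be given by Proposition~\ref{PI} for $N$ and $\eps$. After renumbering the variables, we may assume that the coefficient of $X_1\cdots X_k$ is not zero. Choose orthonormal vectors $e_0,\dots,e_k\in E\HH$, and define $V_i\in\LL(\HH)$ by $V_i\xi=\langle\xi,e_i\rangle e_{i-1}$ for $1\leq i\leq k$. The product $V_{\sigma(1)}\cdots V_{\sigma(k)}$ is non-zero only for $\sigma=\mathrm{id}$. Hence $P(V_1,\dots,V_k)\ne0$.

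Since $V_i=V_iE$ and $T$ is invertible on $E\HH$, we can write $V_i=W_iT$ with $W_i\in\LL(\HH)$. The expression $P(W_1T,\dots,W_kT)$ is strongly continuous in each $W_i$ separately. So we can replace the $W_i$, one at a time, by elements of $\pi(\CA)$. This gives $x_1,\dots,x_k\in\CA$ such that
$$
Y=P\big(\pi(x_1)T,\dots,\pi(x_k)T\big)\ne0 .
$$
Define
$$
y_n=P\big(x_1g_n(b),\dots,x_kg_n(b)\big)\in\CA .
$$
By the first step, $\pi(y_n)\to Y$ strongly. Therefore
\begin{equation}\label{large}
\liminf_{n\to\infty}\|\pi(y_n)\|>0 .
\end{equation}
Below, $C_1,C_2,\dots$ are positive constants which do not depend on $n$, $p$ or $\tau$. By \eqref{degree} and \eqref{deg-gn},
\begin{equation}\label{deg-yn}
d(y_n)\le nk\,d(b)+C_1 .
\end{equation}

\step{Third step} we estimate $p(y_n)$ for $p\in\CS$.

Let $\tau\in\widehat{B_p}$, and let $Q$ be the spectral projection of $\tau(b)$ for $(\theta(p),\infty)$. Since $\theta(p)>s_N(p,b)$, the rank of $Q$ is at most $N$. Write
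$$
\tau(x_ig_n(b))=Z_i'+Z_i'',\qquad Z_i'=\tau(x_ig_n(b))\,Q .
$$
We apply Lemma~\ref{Cutoff}(ii) once with $\theta=M$ and once with $\theta=\theta(p)$. This gives
$$
\|Z_i'\|\le C_2(\kappa M)^n,\qquad\|Z_i''\|\le C_2(\kappa\,\theta(p))^n .
$$
By multilinearity, $\tau(y_n)$ is a sum of $2^k$ values of $P$, in each of which the $i$-th variable is either $Z_i'$ or $Z_i''$. Since $Z_i'=Z_i'Q$, Proposition~\ref{PI} shows that every term with more than $\eps k$ variables $Z_i'$ vanishes. We bound the remaining terms using $\theta(p)\le M$, and take the supremum over $\tau$. The result is
\begin{equation}\label{small}
p(y_n)\le C_3\big(\kappa\,M^{\eps}\,\theta(p)^{1-\eps}\big)^{nk}.
\end{equation}

\step{Fourth step} we apply the Jensen inequality to $y_n$.

By \eqref{deg-yn} and \eqref{small},
$$
\log\|\pi(y_n)\|\le C_1+\log C_3+nk\Big(d(b)+\log\kappa+\eps\log M+(1-\eps)\int_\CS\log\theta\,dm\Big).
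$$
In view of \eqref{large}, the expression in brackets is non-negative. Letting $\eps\to0$ and $\delta\to0$, we obtain \eqref{goal}.
\end{proof}

\begin{proposition}\label{Primitive}
Let $m$ be a minimal Jensen measure for $\pi$. Then $m$-almost every $p\in\CS$ is primitive.
\end{proposition}

\begin{proof}
Let $I$ be a closed ideal of $B$. For $p\in\CS$, define $p_I,p^I\in\CS$ by
\begin{align*}
p_I(x)&=\sup\{\|\tau(x)\|:\tau\in\widehat{B_p},\ \tau(I)\ne0\},\\
p^I(x)&=\sup\{\|\tau(x)\|:\tau\in\widehat{B_p},\ \tau(I)=0\},
\end{align*}
where $\sup\emptyset=0$. Then $p=\max\{p_I,p^I\}$. If $(u_n)$ is an approximate unit of $I$, we have $p_I(x)=\sup_np(xu_n)$ and $p^I(x)=\lim_np(x-xu_n)$. So $p_I$ and $p^I$ are Borel functions of $p$, and
$$
\Omega_I=\{p\in\CS:\ p_I\ne p\ \text{ and }\ p^I\ne p\}
$$
is a Borel set. It contains no primitive seminorm.

We claim that $m(\Omega_I)=0$. Assume the contrary. Then
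$$
c:=\int_\CS\max\{\Phi(p_I),\Phi(p^I)\}\,dm(p)<\int_\CS\Phi\,dm .
$$
Let $\CK=\{\nu\in\Prob(\CS):\int\Phi\,d\nu\le c\}$, a compact convex set. Given $x\in\CA$ with $\pi(x)\ne0$, consider the Borel map which sends $p$ to $p_I$ if $p_I(x)\ge p^I(x)$, and to $p^I$ otherwise. This map does not change the value of the seminorm at $x$. So the image $\nu$ of $m$ under it lies in $\CK$ and satisfies
$$
\int h_x\,d\nu=\int h_x\,dm\ge0.
$$
By Lemma~\ref{Minimax}, $\CK$ contains a Jensen measure. This contradicts the minimality of $m$ and proves the claim.

Since $B$ is separable, there are countably many ideals $I_j$ whose spectra form a basis for the topology of $\widehat B$. Let $p\ne0$ be a seminorm which is not primitive. A separable prime $C^*$-algebra is primitive \cite[4.3.6]{Pedersen}, so $B_p$ is not prime. Thus $\widehat{B_p}$ has two disjoint non-empty open subsets $O_1$ and $O_2$. Choose $I=I_j$ with $\emptyset\ne\widehat I\cap\widehat{B_p}\subset O_1$. Then $p^I$ vanishes on $I$, while $p$ does not. Similarly, $p_I$ vanishes on the ideal of $B_p$ with spectrum $O_2$, while $p$ does not. Hence $p\in\Omega_{I_j}$.

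So the set of non-primitive seminorms is $\{0\}\cup\bigcup_j\Omega_{I_j}$, which is a Borel set of measure zero.
\end{proof}

To prove Theorem~\ref{Jensen}, take $A=\mathbf C$ and let $m$ be a minimal Jensen measure for $\pi$. The set of primitive seminorms is Borel isomorphic to $\Prim B$, because the Borel structure of $\Prim B$ is generated by the functions $\tau\mapsto\|\tau(x)\|$. By Proposition~\ref{Primitive}, we can view $m$ as a measure on $\Prim B$. The first inequality holds by definition. The second one follows from Proposition~\ref{Key} and Lemma~\ref{Essential}(iii).\qed

\subsection{Proof of Theorem~\ref{Crossed}}

We will use that both the type I property and the CCR property pass to quotients and to $C^*$-subalgebras \cite[4.2.4, 4.3.5]{Dixmier-C*}, and that both are invariant under Morita equivalence \cite{HRW}. In particular, the ``only if'' parts of (i) and (ii) hold. Let $\pi$ be an irreducible representation of $A\rtimes G$, and let $m$ be a minimal Jensen measure for $\pi$.

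\medskip
(i) Assume that $B=A\rtimes_rG$ is of type I. Suppose, by contradiction, that $\pi(A\rtimes G)$ contains no non-zero compact operator. Then the quotient map to the Calkin algebra is injective, hence isometric, on $\pi(A\rtimes G)$. So $\|\pi(x)\|_\ess=\|\pi(x)\|$ for all $x\in\CA$.

Proposition~\ref{Key} now says that the image $m_e$ of $m$ under the Borel map $p\mapsto p_e$ is again a Jensen measure for $\pi$. By Lemma~\ref{Essential}(ii), we have $\Phi(p_e)<\Phi(p)$ for all $p\ne0$. As $m(\{0\})=0$, it follows that
$$
\int\Phi\,dm_e<\int\Phi\,dm,
$$
which contradicts the minimality of $m$. Thus the image of every irreducible representation of $A\rtimes G$ contains a non-zero compact operator, and $A\rtimes G$ is of type I.

\medskip
(ii) Assume that $B$ is CCR. By Lemma~\ref{Essential}(iii), $p_e=0$ for every primitive $p$. By Proposition~\ref{Primitive}, $p_e=0$ for $m$-almost every $p$. So Proposition~\ref{Key} shows that $\|\pi(x)\|_\ess=0$ for all $x\in\CA$. Since $\CA$ is dense in $A\rtimes G$, the image of $\pi$ consists of compact operators.

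\medskip
(iii) Let $G$ act diagonally on $D=A\otimes C(G/H)$. By Green's imprimitivity theorem (\cite{Green}; see also \cite[Chapter 4]{Williams}), $D\rtimes G$ is Morita equivalent to $A\rtimes H$. Hence $D\rtimes G$, and with it the quotient $D\rtimes_rG$, is of type I (respectively, CCR).

Since $G/H$ is compact, $a\mapsto a\otimes1$ is an equivariant embedding of $A$ into $D$. Reduced crossed products preserve embeddings, so $A\rtimes_rG$ is a $C^*$-subalgebra of $D\rtimes_rG$. It is therefore of type I (respectively, CCR). By (i) and (ii), the same is true of $A\rtimes G$.\qed

\medskip
Taking $A=\mathbf C$, we obtain Theorems~\ref{Main}, \ref{Cocompact} and~\ref{CCR}.

\subsection{Proof of Corollary~\ref{Algebraic}}

Let $\widetilde G$ be a locally compact central extension of $\GG(\kk)$ by a finite group $F$ of order $n\ge1$. Let $\TT$ be a maximal $\kk$-split torus of $\GG$. Let $\UU$ be the unipotent radical of a minimal parabolic $\kk$-subgroup of $\GG^0$ containing $\TT$. Put $S=\TT(\kk)$ and $U=\UU(\kk)$. The subgroup $US$ is closed and cocompact in $\GG(\kk)$ \cite[\S 9]{BT}. So its inverse image $\widetilde H$ is closed and cocompact in $\widetilde G$. We write $\tilde g$ for any lift to $\widetilde G$ of an element $g\in\GG(\kk)$.

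For $s\in S$, the element $\beta(s)=\tilde s^{\,2n}$ does not depend on the lift, and it depends continuously on $s$. Commutators of lifts of elements of $S$ lie in the central subgroup $F$. Hence
$$
(\tilde s\tilde t\,)^{2n}=\tilde s^{\,2n}\,\tilde t^{\,2n}\,[\tilde t,\tilde s]^{n(2n-1)}=\tilde s^{\,2n}\,\tilde t^{\,2n},
$$
and $\beta:S\to\widetilde H$ is a homomorphism.

The abstract group $U$ is an iterated central extension of $\mathbf Q$-vector spaces. Therefore $H^1(U,F)=H^2(U,F)=0$, and there is a unique homomorphism $\gamma:U\to\widetilde H$ lifting the inclusion of $U$. It is continuous, because $\gamma(u^n)=\tilde u^{\,n}$ and $u\mapsto u^n$ is a homeomorphism of $U$. By uniqueness,
$$
\beta(s)\gamma(u)\beta(s)^{-1}=\gamma(s^{2n}us^{-2n})\qquad\text{for all}\quad s\in S,\ u\in U.
$$

Let $\mathbf B=\UU\rtimes\TT$, where $s\in\TT$ acts on $\UU$ by conjugation with $s^{2n}$. This is a $\kk$-split solvable group, so $\mathbf B(\kk)$ is of type I by the solvable case of \cite{BE}. The map $(u,s)\mapsto\gamma(u)\beta(s)$ is a continuous homomorphism $\mathbf B(\kk)\to\widetilde H$. Its image $H$ has finite index in $\widetilde H$, since the $2n$-th powers have finite index in $\kk^\times$. By Baire's theorem and the open mapping theorem, $H$ is open in $\widetilde H$ and is isomorphic to a quotient of $\mathbf B(\kk)$.

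Thus $H$ is a closed cocompact subgroup of $\widetilde G$ of type I. By Theorem~\ref{Cocompact}, $\widetilde G$ is of type I.\qed

\begin{thebibliography}{HRW}

\bibitem[AL]{AL} S.~A. Amitsur and J. Levitzki, \emph{Minimal identities for algebras}, Proc. Amer. Math. Soc. \textbf{1} (1950), 449--463.

\bibitem[BE]{BE} B. Bekka and S. Echterhoff, \emph{On unitary representations of algebraic groups over local fields}, Represent. Theory \textbf{25} (2021), 508--526.

\bibitem[Be]{Bernstein} I.~N. Bernstein, \emph{All reductive $p$-adic groups are tame}, Funct. Anal. Appl. \textbf{8} (1974), 91--93.

\bibitem[Bi]{Bishop} E. Bishop, \emph{Holomorphic completions, analytic continuation, and the interpolation of semi-norms}, Ann. of Math. \textbf{78} (1963), 468--500.

\bibitem[BT]{BT} A. Borel and J. Tits, \emph{Groupes r\'eductifs}, Publ. Math. IH\'ES \textbf{27} (1965), 55--150.

\bibitem[CC]{CC} P.-E. Caprace and M. Carter, \emph{The type I dichotomy for two-step nilpotent locally compact groups}, arXiv:2509.26212.

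\bibitem[CKM]{CKM} P.-E. Caprace, M. Kalantar and N. Monod, \emph{A type I conjecture and boundary representations of hyperbolic groups}, arXiv:2110.00190.

\bibitem[CHH]{CHH} M. Cowling, U. Haagerup and R. Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. \textbf{387} (1988), 97--110.

\bibitem[D1]{Dixmier-alg} J. Dixmier, \emph{Sur les repr\'esentations unitaires des groupes de Lie alg\'ebriques}, Ann. Inst. Fourier \textbf{7} (1957), 315--328.

\bibitem[D2]{Dixmier-C*} J. Dixmier, \emph{$C^*$-algebras}, North-Holland, 1977.

\bibitem[Gl]{Glimm} J. Glimm, \emph{Type I $C^*$-algebras}, Ann. of Math. \textbf{73} (1961), 572--612.

\bibitem[Go]{Godement} R. Godement, \emph{A theory of spherical functions. I}, Trans. Amer. Math. Soc. \textbf{73} (1952), 496--556.

\bibitem[GK]{GK} E.~C. Gootman and R.~R. Kallman, \emph{The left regular representation of a $p$-adic algebraic group is type I}, in: Studies in algebra and number theory, Academic Press, 1979, 273--284.

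\bibitem[Gr]{Green} P. Green, \emph{The local structure of twisted covariance algebras}, Acta Math. \textbf{140} (1978), 191--250.

\bibitem[HP]{HP} U. Haagerup and A. Przybyszewska, \emph{Proper metrics on locally compact groups, and proper affine isometric actions on Banach spaces}, preprint, 2006.

\bibitem[HC]{HC} Harish-Chandra, \emph{Representations of a semisimple Lie group on a Banach space. I}, Trans. Amer. Math. Soc. \textbf{75} (1953), 185--243.

\bibitem[HM]{HM} C. Houdayer and B. Morando, \emph{The type I conjecture for locally compact groups acting on trees}, arXiv:2611.34793.

\bibitem[HRW]{HRW} A. an Huef, I. Raeburn and D.~P. Williams, \emph{Properties preserved under Morita equivalence of $C^*$-algebras}, Proc. Amer. Math. Soc. \textbf{135} (2007), 1495--1503.

\bibitem[Ka]{Kallman} R.~R. Kallman, \emph{Certain topological groups are type I. II}, Advances in Math. \textbf{10} (1973), 221--255.

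\bibitem[La]{Lance} E.~C. Lance, \emph{On nuclear $C^*$-algebras}, J. Funct. Anal. \textbf{12} (1973), 157--176.

\bibitem[Ma]{Mackey} G.~W. Mackey, \emph{Induced representations and normal subgroups}, in: Proc. Internat. Sympos. Linear Spaces (Jerusalem, 1960), 1961, 319--326.

\bibitem[Pe]{Pedersen} G.~K. Pedersen, \emph{$C^*$-algebras and their automorphism groups}, Academic Press, 1979.

\bibitem[Re]{Regev} A. Regev, \emph{Existence of identities in $A\otimes B$}, Israel J. Math. \textbf{11} (1972), 131--152.

\bibitem[Wi]{Williams} D.~P. Williams, \emph{Crossed products of $C^*$-algebras}, Math. Surveys Monogr. \textbf{134}, Amer. Math. Soc., 2007.

\end{thebibliography}

\end{document}
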